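\documentclass[prd,nofootinbib]{revtex4}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\g}{\mathfrak g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\scri}{\mathcal I^+}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Late-time tails of Yang-Mills fields without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the late-time tail of Yang-Mills fields on Minkowski spacetime for smooth localized initial data of any size, without symmetry assumptions, and for any compact semisimple gauge group. The amplitude of the $t^{-4}$ tail equals an explicit integral of the radiation field over null infinity. For small data the perturbation series converges and the amplitude starts in the third order, where we give it in closed form. In spherical symmetry this proves a conjecture of Bizo\'n, Chmaj and Rostworowski. We also prove that the amplitude is nonzero for an open and dense set of data, and that compactly supported data realize, to any finite order, every late-time expansion allowed by the field equations.
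\end{abstract}

\maketitle

\section{Introduction}

Smooth solutions of the Yang-Mills equations in $3+1$ dimensions exist for all times. This was shown by Eardley and Moncrief \cite{em} in Minkowski spacetime and by Chru\'sciel and Shatah \cite{cs} in any globally hyperbolic spacetime. Combined with the conformal method \cite{ch,cps,ta}, global existence implies that the curvature of a well localized solution is $O(t^{-4})$ at timelike infinity. Weaker rates are known for more slowly decaying data \cite{wyy}. All these results are upper bounds.

The tail itself was computed by Bizo\'n, Chmaj and Rostworowski \cite{bcr} for small, spherically symmetric, purely magnetic $SU(2)$ fields. They found by formal perturbation theory that it first appears in the third order. They conjectured that their formula approximates the true solution, and left open the convergence of the series. The same rate was seen numerically for self-gravitating fields \cite{pa,rm}, and a cancellation of second-order tails was recently found for axisymmetric gravitational waves \cite{ro}. On the rigorous side, Luk and Oh \cite{lo} proved for a large class of wave equations that the tail is determined by limits of higher radiation fields at null infinity (see also \cite{sz,lx,gk}). Evaluating these limits, and deciding whether they vanish, is a separate problem for each equation. For Yang-Mills fields without symmetry we know of no formula for the amplitude and no lower bound.

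In this paper we obtain three results, none of which assumes any symmetry. First, we give an exact formula for the amplitude, valid for data of any size (Theorem~\ref{t1}). Its starting point is the observation of Newman and Penrose \cite{np} that their constants are the components of the field at timelike infinity. Farkas and Szabados \cite{fs} showed that the nonabelian analogues of these constants are not conserved. We write their total change in terms of the radiation field alone.

Second, for small data we prove that the quadratic part of this formula always cancels, and we express the cubic part through the initial data (Theorem~\ref{t2}). The formula of \cite{bcr} is a special case.

Third, we determine which tails occur. Every finite Taylor expansion at timelike infinity compatible with the equations is attained by compactly supported data (Theorem~\ref{t3}). The rate $t^{-4}$ is attained by generic data, large or small (Theorem~\ref{t4}).

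\section{Large data}

Let $G$ be a compact semisimple Lie group with Lie algebra $\g$. We write $F=dA+A\wedge A$, $D=\partial+[A,\cdot\,]$, $E_i=F_{0i}$, $B_i=\frac12\epsilon_{ijk}F_{jk}$, and $u=t-r$, $v=t+r$, $\omega=x/r$. Initial data for the equations $D^\mu F_{\mu\nu}=0$ are smooth $\g$-valued fields $(A_i,E_i)$ on $\mathbb R^3$ which satisfy the Gauss constraint $D_iE_i=0$. We call them \emph{localized} if, for some $R>0$ and $q\in\g$,
\begin{equation}\label{data}
A=0,\qquad E=q\,\frac{x}{r^3}\qquad\text{for } r\ge R ,
\end{equation}
and \emph{compactly supported} if in addition $q=0$. Convergence of data, and smooth or analytic dependence on parameters, are meant in $C^k(r\le R)$ for every $k$, with $R$ fixed.

The equations are conformally invariant, so we may work on the Einstein cylinder $\mathbb R\times S^3$, where $t\pm r=\tan\frac12(T\pm\chi)$. Timelike infinity $i^+$ is the point $(T,\chi)=(\pi,0)$, spatial infinity $i^0$ is the point $(0,\pi)$, and null infinity $\scri$ is the cone joining them. Let $\chi_R=2\arctan R$, and let $K$ be the closure in the cylinder of the region $t\ge0$, $u\ge-R$. We need the following version of the conformal method, which is proved in the appendix.

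\begin{lemma}\label{l1}
In the gauge $A_T=0$, the solution with localized data is the Coulomb field for $t\ge0$, $u\le -R$, and extends smoothly to a neighborhood of $K$. As an element of $C^k(K)$, for any $k$, it depends continuously on the data, and smoothly or analytically on parameters whenever the data do. If $q=0$, the same holds on every compact subset of the cylinder, and $A=0$ for $\chi\ge\chi_R+|T|$.
\end{lemma}

The functions $y^\mu=x^\mu/(t^2-r^2)$ are smooth, conformally flat coordinates centered at $i^+$. Write $F=\frac12\hat F_{\mu\nu}(y)\,dy^\mu\wedge dy^\nu$ and $C=\hat F(0)$. For $u\ge1$ we have $|y|=O(u^{-1})$, and the Cartesian components of $dy^\mu\wedge dy^\nu$ are $O(u^{-3}v^{-1})$. Hence
\begin{equation}\label{profile}
F=\tfrac12C_{\mu\nu}\,dy^\mu\wedge dy^\nu+O(u^{-4}v^{-1}).
\end{equation}
In particular, for fixed $x$ and $t\to\infty$,
\begin{equation}\label{tail}
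(E,B)=(\cE,\cB)\,t^{-4}+O(t^{-5}),\qquad \cE_i=-C_{0i},\quad \cB_i=\tfrac12\epsilon_{ijk}C_{jk}.
\end{equation}
Our task is to compute the \emph{amplitude} $\cC=\cE-i\cB\in\mathbb C^3\otimes\g$.

Let $m=(e_\theta+ie_\varphi)/\sqrt2$ on the unit sphere, so that $\omega\times m=-im$ and $m\times\bar m=-i\omega$. Let $\eth$ and $\bar\eth$ be the Levi-Civita derivatives of spin-weighted functions along $m$ and $\bar m$. \emph{Throughout, a prime denotes $\eth$ and a dot denotes $\partial_u$.} The Cartesian components of $\omega,m,\bar m$ have spin weights $0,1,-1$ and satisfy
\begin{equation}\label{harm}
\omega'=m,\qquad m'=0,\qquad \bar m'=-\omega,\qquad \bar\eth\bar m=0,\qquad
\int\bar m_im_j\,d\omega=\int\omega_i\omega_j\,d\omega=\frac{4\pi}3\delta_{ij}.
\end{equation}
The gauge covariant derivatives are $\cD=\eth+[A(m),\cdot\,]$ and $\bar\cD=\bar\eth+[A(\bar m),\cdot\,]$.

Near $\scri$ we use the coordinates $(u,s=1/r,\omega)$. The Minkowski metric multiplied by $s^2$ is $2\,du\,\vartheta+2\mu\bar\mu$, where $\vartheta=ds-\frac12s^2du$ and $(\mu,\bar\mu)$ is the coframe dual to $(m,\bar m)$. The curvature splits into chiral halves, $F=\mathcal F+\bar{\mathcal F}$, with
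\[
\mathcal F=\phi_2\,du\wedge\bar\mu+\phi_1\,(du\wedge\vartheta-\mu\wedge\bar\mu)+\phi_0\,\vartheta\wedge\mu .
\]
The field equations together with the Bianchi identity say that $\mathcal F$ is covariantly closed. Three components of this equation are
\begin{equation}\label{null}
D_u\phi_0+\tfrac12D_s(s^2\phi_0)+\cD\phi_1=0,\qquad
D_u\phi_1+\cD\phi_2+\tfrac12s^2\bar\cD\phi_0=0,\qquad
D_s\phi_1=\bar\cD\phi_0 .
\end{equation}
We have $F(\partial_u,\partial_s)=\phi_1+\bar\phi_1$, $F(\partial_s,m)=\phi_0$ and $F(m,\bar m)=\bar\phi_1-\phi_1$. Taking into account the curvature of the sphere, this gives
\[
[D_s,D_u]\phi_0=-[\phi_1+\bar\phi_1,\phi_0],\qquad [D_s,\cD]\phi_1=[\phi_0,\phi_1],\qquad
[\cD,\bar\cD]\phi_0=[\bar\phi_1-\phi_1,\phi_0]-\phi_0 .
\]
Now apply $D_s$ to the first equation in (\ref{null}), use the third one, and set $s=0$. For $\psi=D_s\phi_0|_{s=0}$ we get
\[
D_u\psi-[\phi_1+\bar\phi_1,\phi_0]+\phi_0+\cD\bar\cD\phi_0+[\phi_0,\phi_1]=0 .
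\]
After commuting $\cD$ and $\bar\cD$, the terms with $\bar\phi_1$ cancel, and so do the undifferentiated linear terms. What remains is the balance law
\begin{equation}\label{bal}
D_u\psi=-\bar\cD\cD\phi_0+3[\phi_1,\phi_0].
\end{equation}

From now on all fields are evaluated on $\scri$, in the frame obtained by parallel transport from $i^+$ along the generators. Near $i^+$ this is the restriction of the radial gauge $y^\mu\hat A_\mu=0$. In this frame $A_u=0$, and we call $a=A(\bar m)$ the \emph{radiation field}. Then $\phi_2=\dot a$ and $\cD=\eth+[\bar a,\cdot\,]$.

To find the behavior for $u\to\infty$, note that $y^0+|\vec y\,|=1/u$ and $y^0-|\vec y\,|=s/(2+us)$. Thus $\partial_s$ and $m$ have $y$-components $(2+us)^{-2}(1,-\omega)$ and $u^{-1}(2+us)^{-1}(0,m)$, and
\begin{equation}\label{phi0}
\phi_0=\frac{1}{u(2+us)^3}\,\hat F(y)\big((1,-\omega),(0,m)\big).
\end{equation}
On $\scri$ we have $y=(1,\omega)/2u$, and $\hat A(0)=0$ in the radial gauge. Therefore
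\begin{equation}\label{smooth}
u^2a,\quad u^2\phi_1,\quad u\phi_0\qquad\text{are smooth functions of }(1/u,\omega)\text{ up to }1/u=0 .
\end{equation}
Integrating the first two equations in (\ref{null}) from $u=\infty$, we express the curvature through $a$:
\begin{equation}\label{trans}
\phi_1=\int_u^\infty\cD\dot a\,du,\qquad \phi_0=\int_u^\infty\cD\phi_1\,du .
\end{equation}
Since $C((1,-\omega),(0,m))=-\cE\cdot m-\cB\cdot(\omega\times m)=-\cC\cdot m$, differentiating (\ref{phi0}) in $s$ gives $\psi\to\frac3{16}\,\cC\cdot m$ as $u\to\infty$. Hence $\int\bar m\,\psi\,d\omega\to\frac\pi4\cC$. At the other end, $\psi=0$ for $u\le-R$, because $\phi_0$ vanishes identically for the Coulomb field. Finally, multiply (\ref{bal}) by $\bar m$ and integrate over $\scri$. The term $\bar\eth\cD\phi_0$ drops out because $\bar\eth\bar m=0$, and we obtain our first result.

\begin{theorem}\label{t1}
For localized data of any size, the solution has the asymptotic form (\ref{profile}), (\ref{tail}), with
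\begin{equation}\label{exact}
\cE-i\cB=\frac4\pi\int_{-R}^\infty du\int_{S^2}\bar m\,\Big(3[\phi_1,\phi_0]-[a,\cD\phi_0]\Big)\,d\omega ,
\end{equation}
where $\phi_1$ and $\phi_0$ are given in terms of the radiation field by (\ref{trans}). The integrand is $O(u^{-3})$.
\end{theorem}

\noindent\emph{Remark~1:} Let $\tau=(\tau_1,\tau_2,\tau_3)$ satisfy $[\tau_a,\tau_b]=\epsilon_{abc}\tau_c$, and write $\tau_m=\tau\cdot m$, and similarly for $\bar m$ and $\omega$. The ansatz of \cite{bcr} is gauge equivalent to $A=(w-1)\,\tau\cdot(\omega\times d\omega)$, which obeys $A_T=0$. Here $\omega\cdot B=(w^2-1)\tau_\omega/r^2$, so (\ref{tail}) means that $f=(w-1)/r$ behaves as $c\,r\,t^{-4}$, with $\cB=2c\tau$. If $w=W(u)+w_1(u)s+\dots$, then $\phi_0=-iw_1\tau_m$, $\phi_1=\frac i2(W^2-1)\tau_\omega$, $\cD\phi_0=0$ and $2\dot w_1=W(W^2-1)$. Formula (\ref{exact}) becomes
\[
c=2\int_{-\infty}^\infty\big(W(u)^2-1\big)\int_{-\infty}^uW(\tilde u)\big(W(\tilde u)^2-1\big)\,d\tilde u\,du .
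\]

\noindent\emph{Remark~2:} An exact Coulomb field outside a compact set does not slow down the decay, however large the charge. For the Maxwell-Klein-Gordon system this fact is familiar \cite{pe}.

\section{Small data}

Consider a smooth family of localized data
\begin{equation}\label{family}
(A,E)=\eps(\alpha,\beta)+O(\eps^2).
\end{equation}
The constraint gives $\operatorname{div}\beta=0$. The charge therefore vanishes in the first order, and $\alpha,\beta$ are supported in $r\le R$. If the family is analytic, then by Lemma~\ref{l1} the perturbation series converges in $C^k(K)$ for small $\eps$, and so does the series for $\cC$. Lemma~\ref{l1} also shows that the functions in (\ref{smooth}) depend smoothly on $\eps$. Thus $a=\eps a_1+O(\eps^2(1+|u|)^{-2})$. The same holds for angular derivatives, and $\dot a$ decays one power faster.

The first-order electric field $E_1$ solves the free wave equation with data $(\beta,\ \Delta\alpha-\nabla\operatorname{div}\alpha)$, and $\dot a_1=\lim_{r\to\infty}rE_1\cdot\bar m$. By Kirchhoff's formula, a free wave $\Phi$ satisfies
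\[
\lim_{r\to\infty}4\pi r\Phi=\partial_u\int_{x\cdot\omega=-u}\Phi|_{t=0}\,dS+\int_{x\cdot\omega=-u}\partial_t\Phi|_{t=0}\,dS .
\]
Gradients do not contribute to the $\bar m$ component. Hence $a_1=\dot b_1$, where
\begin{equation}\label{b1}
b_1(u,\omega)=\frac1{4\pi}\,\bar m\cdot\Big(\int_{x\cdot\omega=-u}\alpha\,dS+\int_{x\cdot\omega>-u}\beta\,d^3x\Big).
\end{equation}
As $\int\beta\,d^3x=0$, the function $b_1$ vanishes for $|u|\ge R$.

Formula (\ref{exact}) seems to predict a tail of order $\eps^2$, but this term cancels. To exhibit the cancellation, define for the exact solution
\begin{equation}\label{bn}
b=-\int_u^\infty a\,du,\qquad n=\int_u^\infty[\bar a,\dot a]\,du,\qquad k=\int_u^\infty\big(n'+[\bar a,\phi_1]\big)\,du .
\end{equation}
Then (\ref{trans}) reads
\begin{equation}\label{split}
\phi_1=-a'+n,\qquad \phi_0=b''+k ,
\end{equation}
and the expression in parentheses in (\ref{exact}) equals $-Q+N$, where
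\[
Q=3[a',b'']+[a,b'''],\qquad N=-3[a',k]-[a,k']+3[n,\phi_0]-[a,[\bar a,\phi_0]] .
\]
Since $a=\dot b$, the Leibniz rule gives the identity
\begin{equation}\label{key}
2Q=[a,b]'''+\partial_u\big([b,b''']+3[b',b'']\big).
\end{equation}
The first term does not contribute to (\ref{exact}), because $\bar m'''=0$ by (\ref{harm}). The second leaves only a boundary term at $u=-R$, since $b=O(u^{-1})$ at infinity. At $u=-R$ we have $b_1=0$, so $b=O(\eps^2)$ there. Thus $Q$ contributes only $O(\eps^4)$.

The remainder $N$ is $O(\eps^3(1+|u|)^{-5})$. Up to an error $O(\eps^4)$ in its integral we may replace $b$ by $\eps b_1$, $\phi_0$ by $b''$, and $\phi_1$ by $-a'$. Then $b$ has compact support, and $\dot k=S-n'$ with $S=[\bar a,a']$. Integration by parts in $u$ turns $N$ into
\[
3[b',S-n']+[b,S'-n'']+3[n,b'']-[a,[\bar a,b'']] .
\]
Next we multiply by $\bar m$ and integrate by parts on the sphere. The terms containing $S$ give $[3\bar mb'-(\bar mb)',S]$. Those containing $n$ give $[3(\bar mb')'-(\bar mb)''-3\bar mb'',n]$. Using (\ref{harm}) we arrive at the cubic functional
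\begin{equation}\label{Gamma}
\Gamma[b]=\frac4\pi\int du\int_{S^2}\Big(\big[n,\ \bar mb''+\omega b'-mb\big]
+\big[2\bar mb'+\omega b,\ [\bar a,a']\big]-\bar m\,\big[a,[\bar a,b'']\big]\Big)\,d\omega ,
\end{equation}
in which $a=\dot b$ and $n$ is given by (\ref{bn}). We have shown that $\cC=\eps^3\Gamma[b_1]+O(\eps^4)$.

If the data (\ref{family}) are compactly supported for all $\eps$, the same calculation gives the field at every late point. For a point $p=(T,z)$ of $\mathbb R\times S^3$, let $p^-=(T-\pi,-z)$. This is where the past null geodesics from $p$ first refocus, and $(i^+)^-=i^0$. The connected conformal group of the cylinder is transitive and commutes with the map $p\mapsto p^-$.

Suppose that $p$ lies in the region $t>r+R$, or is close to $i^+$. Then $p^-$ lies in the open set $\chi>\chi_R+|T|$, where $A=0$. Choose a conformal map $\Lambda$ with $\Lambda(i^+)=p$. The solutions $\Lambda^*A$ vanish near $i^0$, so they come from a smooth family of compactly supported data. Restoring the gauge $A_T=0$ requires a transformation of the form $1+O(\eps)$, which does not affect the leading order. The preceding result, applied to $\Lambda^*A$, therefore gives $F(p)$. We summarize.

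\begin{theorem}\label{t2}
For every smooth family (\ref{family}) of localized data,
\begin{equation}\label{third}
\cE-i\cB=\eps^3\,\Gamma[b_1]+O(\eps^4),
\end{equation}
with $b_1$ and $\Gamma$ given by (\ref{b1}) and (\ref{Gamma}). For analytic families the expansion in $\eps$ converges. If the data are compactly supported, then $F=\eps^3F_3+O(\eps^4)$ locally in the region $t>r+R$ and near $i^+$. The field $F_3$ depends only on the linearized solution. Its value at $p$ is obtained by applying (\ref{third}) to the pullback of that solution by $\Lambda$.
\end{theorem}

\noindent\emph{Remark~3:} Let us evaluate $\Gamma$ for $b=\kappa h(u)\tau_{\bar m}$, with $h$ real and compactly supported, and $|\kappa|=1$. We have $b'=-\kappa h\tau_\omega$, $b''=-\kappa h\tau_m$, $[\tau_m,\tau_{\bar m}]=-i\tau_\omega$, $[\tau_\omega,\tau_m]=-i\tau_m$, and $n=\frac i2\dot h^2\tau_\omega$. The three terms in (\ref{Gamma}) equal $\kappa h\dot h^2$ times
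\[
\tfrac12(m\tau_{\bar m}-\bar m\tau_m),\qquad 2\bar m\tau_m+\omega\tau_\omega,\qquad 0,
\]
respectively. By (\ref{harm}),
\begin{equation}\label{dipole}
\Gamma[\kappa h\tau_{\bar m}]=16\,\kappa\,\tau\int h\dot h^2\,du .
\end{equation}
The ansatz of Remark~1 with $W=1+\eps\dot h+\dots$ corresponds to $\kappa=i$. Hence $t^4f(t,r)\to c(\eps)\,r$, where $c(\eps)=-8\eps^3\int h\dot h^2du+O(\eps^4)$. For data linear in $\eps$, the function $c(\eps)$ is analytic. This proves the conjecture of \cite{bcr}, where $h$ is called $a$, and answers the question of convergence raised there.

\medskip
\noindent\emph{Remark~4:} Every smooth, compactly supported pair $(\alpha,\beta)$ with $\operatorname{div}\beta=0$ occurs in (\ref{family}). Take $A=\eps\alpha$ and $E=\eps\beta+X$, where $X$ is the radial field obtained by integrating $D_iX_i=-\eps^2[\alpha_i,\beta_i]$ outward from the origin. Beyond the supports, $X=(q+\Delta_{S^2}\sigma)x/r^3$ for some function $\sigma(\omega)$. There we replace $X$ by the divergence-free field $(q+\zeta\Delta_{S^2}\sigma)x/r^3-r^{-1}\partial_r\zeta\,\nabla_{S^2}\sigma$, where $\zeta(r)$ decreases from $1$ to $0$.

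\section{Prescribed and generic tails}

We now use Theorem~\ref{t2} to build solutions with a given tail. In this section $F_3$ is regarded as a germ at $i^+$. It is a free Maxwell field, because in the radial gauge both $F$ and $A$ are $O(\eps^3)$ near $i^+$.

The first step is a superposition rule. Suppose that free fields $\mathsf F_l$, and also their combination $\sum_lx_l\mathsf F_l$, are linearizations of compactly supported families. Suppose further that the supports of the $\mathsf F_l$ meet $\scri$ inside disjoint open intervals $I_l$ of $u$. Then, near $i^+$,
\begin{equation}\label{add}
F_3\Big[\sum_lx_l\mathsf F_l\Big]=\sum_lx_l^3\,F_3[\mathsf F_l].
\end{equation}
For $p$ near $i^+$ we can take $\Lambda$ near the identity, which preserves the hypotheses. It is therefore enough to prove (\ref{add}) for $\Gamma$. Let $b_l$ and $n_l$ correspond to $\mathsf F_l$. The function $b_l$ has compact support and $\ddot b_l=0$ outside $I_l$, so it is supported in $I_l$. Cross terms can thus come only from the first bracket in (\ref{Gamma}). They are multiples of
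\[
\int_{S^2}\Big[\nu_j,\ \int\big(\bar mb_l''+\omega b_l'-mb_l\big)\,du\Big]\,d\omega,\qquad \nu_j=n_j|_{u=-\infty},
\]
with $I_j$ later than $I_l$. By (\ref{b1}), $4\pi\int b_l\,du=\bar m\cdot\int(\alpha+(x\cdot\omega)\beta)\,d^3x$. The matrix $\int x_i\beta_k\,d^3x$ is antisymmetric because $\operatorname{div}\beta=0$. Hence $\int b_l\,du=\bar m\cdot\xi$ with a constant $\xi\in\mathbb C^3\otimes\g$, and by (\ref{harm}) the inner integral is the constant $-\xi$. On the other hand, $\phi_1=0$ at early times when $q=0$. Integrating the first equation in (\ref{split}) over the sphere then gives $\int\nu_j\,d\omega=0$. So the cross terms vanish, which proves (\ref{add}).

Our building blocks are the free fields with vector potentials
\begin{equation}\label{pulse}
\nabla\times(\Phi\tau)\qquad\text{and}\qquad\nabla\times\nabla\times(\Phi\tau),\qquad \Phi=\frac{H(t-r)-H(t+r)}r .
\end{equation}
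Here $H\in C_c^\infty(-1,1)$, and $\tau$ is any triple in $\g$ as in Remark~1. We call these fields and their spacetime translates \emph{pulses}. The Cauchy data of a pulse satisfy the \emph{nonlinear} constraint. Indeed, $\operatorname{div}E=0$, and if $A_i=Y_{ia}\tau_a$ and $E_i=Z_{ia}\tau_a$, then $[A_i,E_i]=\epsilon_{abc}(Y^TZ)_{ab}\tau_c$. For the first potential, $Y$ and $Z$ are multiples of $\epsilon_{ija}\omega_j$. For the second, they are combinations of $\delta_{ia}$ and $\omega_i\omega_a$. In both cases $Y^TZ$ is symmetric.

The fields (\ref{pulse}) have $b=\kappa h\tau_{\bar m}$ with $(\kappa,h)=(i,H)$ and $(-1,\dot H)$, respectively. In both cases we can arrange that $\int h\dot h^2du\ne0$. In the first, take $h\ge0$. In the second, take for $h$ the difference of two disjoint rescalings of one bump, with equal areas and different widths. The span of all triples $\tau$ is invariant under $SO(3)\times G$. It contains a nonzero element of $\mathbb R^3\otimes\g_k$ for each simple ideal $\g_k$, since $\g_k$ contains $su(2)$. These spaces are irreducible, so the span is $\mathbb R^3\otimes\g$. By (\ref{dipole}), the values $F_3(i^+)$ of pulses thus span all $\g$-valued two-forms at $i^+$.

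The same is true for the higher Taylor coefficients. Let $M_j$ be the real space of Maxwell fields whose $y$-components are homogeneous polynomials of degree $j$. It is the space of symmetric spinors with $j+2$ unprimed and $j$ primed indices \cite[Sec.~5.10]{pr}. This representation of the Lorentz group is irreducible over $\mathbb C$ and is not isomorphic to its conjugate, so it is irreducible over $\mathbb R$.

The translations $\partial/\partial x^\mu$ are homogeneous quadratic vector fields in $y$. Their Lie derivatives $P_\mu$ therefore map $M_j$ to $M_{j+1}$. The subspace $\sum_\mu P_\mu M_j$ is Lorentz invariant. It is nonzero, because a nonzero element of $M_j$ decays as $t\to\infty$ and so is not annihilated by $P_0$. Hence
\begin{equation}\label{gen}
\textstyle\sum_\mu P_\mu M_j=M_{j+1}.
\end{equation}

Fix an order $\ell$ and let $J=\bigoplus_{j\le\ell}M_j\otimes\g$. For a pulse $\mathsf F$, let $\iota(\mathsf F)\in J$ be the Taylor polynomial of $F_3[\mathsf F]$. Since $F_3$ depends only on the linearized solution, $\iota$ commutes with translations. The span of all $\iota(\mathsf F)$ is thus invariant under the $P_\mu$, and it projects onto $M_0\otimes\g$. By (\ref{gen}) and induction on $j$, it is all of $J$.

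Translations act on $J$ polynomially, so the pulses with centers in any given open set of spacetime already span $J$. We can therefore choose pulses $\mathsf F_l$, $1\le l\le\dim J$, centered in the sets $10l<-t<10l+1$, $r<1$, such that the $\iota(\mathsf F_l)$ form a basis. Their supports meet $\scri$ in disjoint intervals, and their data $d_l$ at $t=0$ lie in disjoint shells. Consequently $\sum_lx_ld_l$ satisfies the constraint for all real $x_l$.

Let $F^{(j)}$ be the Taylor term of degree $j$ of the corresponding solution in the radial gauge. Let $\Pi_j$ be a fixed linear projection onto $M_j\otimes\g$, and put $\Psi=(\Pi_jF^{(j)})_{j\le\ell}\in J$. By Lemma~\ref{l1}, $\Psi$ is analytic in $(x_l)$. By Theorem~\ref{t2} and (\ref{add}),
\[
\Psi=\sum_lx_l^3\,\iota(\mathsf F_l)+O(|x|^4).
\]
In the variables $x_l^3$ this is a linear isomorphism plus a continuous error of order $4/3$. By Brouwer's theorem its image contains a neighborhood of zero. The dilation $A\mapsto\lambda A(\lambda t,\lambda x)$ multiplies $F^{(j)}$ by $\lambda^{-2-j}$. Hence compactly supported data attain every value of $\Psi$ in $J$.

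Finally, $\Psi$ determines all $F^{(j)}$ with $j\le\ell$. Indeed, in the radial gauge the Taylor term of $A$ of degree $i+1$ is determined by $F^{(i)}$. If two solutions have the same $F^{(i)}$ for $i<j$, the field equations show that their terms $F^{(j)}$ differ by an element of $M_j\otimes\g$. This difference vanishes if its projection does. We have proved the following.

\begin{theorem}\label{t3}
Let $\hat F_*$ be the curvature, in the radial gauge, of any smooth Yang-Mills field defined near $y=0$, and let $\ell\ge0$. There are compactly supported data whose solution satisfies $\hat F=\hat F_*+O(|y|^{\ell+1})$ in the radial gauge. In particular, every amplitude $(\cE,\cB)$ occurs. Moreover, for every integer $\gamma\ge4$ there are compactly supported data for which $t^{\gamma}(|E|+|B|)$ has a finite nonzero limit at each fixed $x$.
\end{theorem}

For the last statement, take $\ell=\gamma-4$, and let $\hat F_*$ be the abelian field obtained by applying $P_0^{\,\ell}$ to a nonzero constant field.

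The faster rates are exceptional. To prove this for large data we need one fact about the constraint, which is established in the appendix.

\begin{lemma}\label{l2}
Any two localized data sets lie on a real-analytic curve of localized data, parametrized by $\mathbb R$. If both are compactly supported, the curve can be chosen to consist of compactly supported data.
\end{lemma}

Let $\mathcal P$ be a nonzero real polynomial in $(\cE,\cB)$. By Theorem~\ref{t3} there are compactly supported data with $\mathcal P\ne0$. Join any given data to them by Lemma~\ref{l2}. By Lemma~\ref{l1}, $\mathcal P$ is analytic along the curve, so its zeros there are isolated. Since $\mathcal P$ also depends continuously on the data, we conclude:

\begin{theorem}\label{t4}
The condition $\mathcal P(\cE,\cB)\ne0$ holds on an open and dense subset of all localized data, and on an open and dense subset of all compactly supported data. In particular, for generic data of any size, both $|E|$ and $|B|$ decay exactly as $t^{-4}$ at each fixed $x$.
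\end{theorem}

\section{Conclusions}

For localized data on Minkowski spacetime, the amplitude of the Yang-Mills tail is the total change of the Newman-Penrose quantities along null infinity, and it is given exactly by (\ref{exact}). The absence of a second-order tail found in \cite{bcr} does not depend on spherical symmetry. It follows from the identity (\ref{key}), which relies on the coefficient $3$ in the balance law. The third-order tail is generically present, and it is flexible enough to produce any late-time expansion to finite order.

Our proofs use smoothness at $i^+$. They do not cover data with general power-law fall-off, or the Schwarzschild background. In the latter case the mass changes $\vartheta$ only at order $s^3$, so (\ref{bal}) still holds for fields that are smooth at $\scri$. Relating it to the tail would require decay estimates which we have not attempted here.

\subsection*{Appendix}

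\noindent\emph{Proof of Lemma~\ref{l1}.} We use the theorem of \cite{cs}: for a compact gauge group, smooth data satisfying the constraint on a Cauchy surface of a four-dimensional globally hyperbolic spacetime have a global smooth solution, unique up to gauge.

In the gauge $A_T=0$, the triple $U=(A,E,B)$ of cylinder components obeys
\[
\partial_TA=E,\qquad \partial_TE=-D\times B,\qquad \partial_TB=D\times E .
\]
This is a symmetric hyperbolic system $LU=\mathcal N(U,U)$, with a fixed linear operator $L$ and a symmetric bilinear map $\mathcal N$ containing no derivatives. The Coulomb field is $A=TE$, $E=q\,d\chi/\sin^2\chi$, $B=0$.

The solution exists in Minkowski spacetime. By finite speed of propagation it is the Coulomb field for $\chi\ge\chi_R+T$. For $0<T_1<(\pi-\chi_R)/2$ we can thus continue it, as the Coulomb field, to the slab $0\le T\le T_1$, $\chi<\pi$. Applying \cite{cs} again on the domain of dependence of $\{T=T_1,\ \chi<\pi\}$, we obtain a smooth solution for $T\geq 0$, $\chi<\pi$, $T+\chi<\pi+T_1$.

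Let $K_\delta=\{T\ge0,\ T+\chi\le\pi+\delta\}$. Choose $\delta<T_1$ so small that the part of $K_\delta$ with $\chi\ge\pi-\delta$ lies in the Coulomb region and is disjoint from $K$. In that part, multiply $1/\sin^2\chi$ by a cutoff which vanishes near $\chi=\pi$. The modified field violates the constraint but still solves $LU=\mathcal N(U,U)$. It is smooth on $K_\delta$ and unchanged on $K$. Its data are smooth on $S^3$ and depend polynomially on the original data.

Fix one such solution $U_0$, and extend it smoothly to $[0,\pi+\delta]\times S^3$. On this set consider
\[
LV=2\mathcal N(U_0,V)+\mathcal N(V,V).
\]
For $k\ge2$, the space $H^k(S^3)$ is an algebra and the linearized problem is well posed in it. By the analytic implicit function theorem, small data in $H^k$ give a solution $V\in C([0,\pi+\delta];H^k)$ which depends analytically on them. Since $K_\delta$ is the causal past of a point, $V=U-U_0$ on $K_\delta$ for every nearby solution $U$. As $k$ is arbitrary, the equation and the Sobolev embedding give the asserted dependence. If $q=0$, the data are already smooth on $S^3$, and the same argument applies on any bounded interval of $T$. \qed

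\medskip
\noindent\emph{Proof of Lemma~\ref{l2}.} We combine two known devices for underdetermined equations: integration along rays, used for the Gauss constraint in \cite{ot}, and algebraic solvability in the sense of Gromov \cite{gr}.

Let $(A^0,E^0)$ and $(A^1,E^1)$ satisfy (\ref{data}) with the same $R$. Put $A^\lambda=(1-\lambda)A^0+\lambda A^1$, and define $E^\lambda$ likewise. The Gauss expression of $(A^\lambda,E^\lambda)$ is quadratic in $\lambda$ and vanishes at $\lambda=0,1$. Hence it equals $\lambda(\lambda-1)\rho$, where $\rho=[A^1_i-A^0_i,E^1_i-E^0_i]$ is supported in $r\le R$.

Choose a regular element $\xi_1\in\g$, and an element $\xi_2$ with a nonzero component in every root plane of $\xi_1$. Their common centralizer is trivial. Therefore the map $(\eta_1,\eta_2)\mapsto[\xi_1,\eta_1]+[\xi_2,\eta_2]$ is onto $\g$, and it has a linear right inverse $(S_1,S_2)$.

Take a small ball $O$ in $\{r>R,\ x^3>0\}$, with center $x_*$, and use the coordinates $z^1=x^1/x^3$, $z^2=x^2/x^3$, $z^3=r$ in it. Let $\zeta\in C_c^\infty(O)$ be equal to $1$ on a smaller concentric ball $O_1$. For a real parameter $\kappa$ set
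\[
A=A^\lambda+\kappa\,\zeta\, r\,(\xi_1dz^1+\xi_2dz^2).
\]
The added term has no radial component, while $E^\lambda$ is radial in $O$. So with this connection we still have $D_iE^\lambda_i=\lambda(\lambda-1)\rho$.

We now solve $D_iX_i=\rho$ with $X$ compactly supported. Let $x_\sigma=x_*+\sigma(x-x_*)$, and let $\mathcal U_\sigma$ be the parallel transport from $x_\sigma$ to $x$ along this ray. The field
\[
X_1(x)=-(x-x_*)\int_1^\infty\mathcal U_\sigma\,\rho(x_\sigma)\,\sigma^2d\sigma
\]
is smooth for $x\ne x_*$, and polar coordinates about $x_*$ show that $D\cdot X_1=\rho$ there. It is supported in the convex hull of $x_*$ and the ball $r\le R$. If $\zeta_1\in C_c^\infty(O_1)$ equals $1$ near $x_*$, then
\[
D\cdot\big((1-\zeta_1)X_1\big)=\rho-\rho_1,\qquad \rho_1=\nabla\zeta_1\cdot X_1 ,
\]
and $\rho_1$ is supported in $O_1$.

In $O_1$ we have $F_{3a}=\kappa\xi_a$ for $a=1,2$ in the coordinates $z$. Let $\varpi\,d^3z$ be the Euclidean volume element. Define an antisymmetric $\Omega^{ij}$ by $\Omega^{12}=0$ and $\Omega^{3a}=\kappa^{-1}\varpi S_a\rho_1$, and put $X_2^i=\varpi^{-1}(\partial_j\Omega^{ij}+[A_j,\Omega^{ij}])$. Then
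\[
D\cdot X_2=\tfrac12\varpi^{-1}[F_{ij},\Omega^{ij}]=\rho_1 .
\]
Thus $X=(1-\zeta_1)X_1+X_2$ solves the equation for $\kappa\ne0$. It is supported in a fixed ball, and $\kappa X$ is analytic in $(\lambda,\kappa)\in\mathbb R^2$.

The pair $(A,\ E^\lambda+\lambda(1-\lambda)X)$ satisfies the constraint and is localized, with charge $(1-\lambda)q^0+\lambda q^1$. Finally, put
\[
\kappa=\mu(1-\mu),\qquad \lambda=\frac{\mu^2}{\mu^2+(1-\mu)^2},\qquad\text{so that}\qquad
\frac{\lambda(1-\lambda)}\kappa=\frac{\mu(1-\mu)}{(\mu^2+(1-\mu)^2)^2}.
\]
The last function is analytic on $\mathbb R$ and vanishes at $\mu=0,1$. The resulting curve is therefore analytic and passes through the two given data sets. \qed

\end{document}
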